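\documentclass[reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\varepsilon}
\newcommand{\w}{\omega}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}^{d-1}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Nor}{\mathcal{N}}
\newcommand{\Hd}{\mathcal{H}^{d-1}}
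\newcommand{\D}{\mathrm{D}}
\newcommand{\fh}{f_{\rm hom}}
\newcommand{\mb}{\overline m}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Entire minimizers of random functionals with linear growth]{Entire minimizers of random integral functionals with linear growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask whether a scalar random integral functional with linear growth has non-constant minimizers on the whole space, that is, whether a random medium contains complete minimizing hypersurfaces. For media generated locally by independent variables we prove that in every dimension $d\geq 3$, and at any contrast, there are almost surely uncountably many of them, provided the homogenized integrand is curved in a set of directions of Hausdorff dimension larger than $13/7$. This condition holds for all isotropic media, where the asymptotic normals form a dense set of dimension at least $d-20/7$, and for a class of anisotropic Poisson media. Under the same condition the disordered Ising ferromagnet has non-constant ground configurations in all dimensions $d\geq 3$.
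\end{abstract}

\maketitle

\section{Introduction}

The variational approach to stochastic homogenization was initiated by Dal Maso and Modica \cite{DMM} for integrands with superlinear growth. It was carried over to linear growth by Abddaimi, Michaille and Licht \cite{AML}, and to degenerate linear growth by Ruf and Zeppieri \cite{RZ}. In the scalar, one-homogeneous case these results concern functionals of the form
\begin{equation}\label{intro:F}
F_\e(\w)(u,A)=\int_A f\Big(\w,\frac{x}{\e},\frac{\mathrm{d}\D u}{\mathrm{d}|\D u|}\Big)\dd|\D u|,
\end{equation}
where $f$ is stationary and ergodic and $f(\w,x,\cdot)$ is a norm. The model case is the weighted total variation, $f(\w,x,\xi)=a(\w,x)|\xi|$. Almost surely, $F_\e(\w)$ $\Gamma$-converges to a functional of the same form, whose integrand is the deterministic norm
\begin{equation}\label{intro:fhom}
\fh(\xi)=\lim_{n\to+\infty}\frac1{|Q_n|}\,\E\Big[\inf\big\{F_1(\cdot)(u,\ol{Q_n}):\ u(x)=\xi\cdot x\text{ outside }Q_n\big\}\Big],
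\end{equation}
with $Q_n=(-n,n)^d$.

This describes minimizers on the macroscopic scale. On the scale of the heterogeneities one would like to see minimizers of $F:=F_1$ on all of $\R^d$. For convex integrands with superlinear growth this is what happens: the gradients of the solutions of the cell problems are weakly compact, and they produce the correctors on which the finer theory is built. With linear growth this compactness is lost. As $n$ increases, the gradient in \eqref{intro:fhom} may concentrate on a sparser and sparser family of hypersurfaces, and then its local limits vanish. Therefore the following basic question is already nontrivial.

\smallskip
\centerline{\emph{Does $F(\w)$ have a non-constant minimizer on $\R^d$?}}
\smallskip

\noindent By the coarea formula, it asks for a complete hypersurface which minimizes the random surface energy under compactly supported perturbations.

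In periodic media the answer is positive. Caffarelli and de la Llave \cite{CdL} constructed minimizers at bounded distance from any given hyperplane; see also \cite{CGN}. In random media this structure breaks down (cf. \cite{BR}), and the question has a long history in its lattice form, where it asks for non-constant ground configurations of the disordered Ising ferromagnet \cite{Ne,BGP}. For $d=2$ these correspond to doubly infinite geodesics in first-passage percolation. They were conjectured not to exist (see \cite{ADH}), and a proof for non-atomic weights is given in the recent preprint \cite{OA}. For $d\geq4$, Bassan, Gilboa and Peled \cite{BGP} obtained non-constant ground configurations when the couplings are sufficiently concentrated, by showing that the interface with flat boundary data stays localized. This route is not expected to be available for $d=3$, where interfaces are predicted to be rough for any amount of disorder \cite{HH}; for simplified models, results in this direction are proven in \cite{BK,DEHP}. Moreover, in no dimension can a non-constant ground configuration be chosen covariantly under all translations \cite{WW}. To our knowledge, no existence result was known in dimension three, or at large contrast in dimension four, either on the lattice or in the continuum.

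\medskip

In the present paper we show that roughness is not an obstruction when $d\geq 3$. We consider integrands which are comparable to $|\xi|$, with arbitrary constants, and depend locally on independent random variables. We call a direction $\nu$ \emph{curved} if the Wulff shape of $\fh$ contains a ball touching its boundary at a point with normal $\nu$, and we let $\Xi$ be the set of these directions. We denote by $\Nor(\w)$ the set of normals at infinity of the complete minimizing hypersurfaces of $F(\w)$. Our main result, Theorem \ref{thm.main}, states that if $\dim_{\mathcal H}\Xi>13/7$, then almost surely
\begin{equation}\label{intro:main}
\dim_{\mathcal H}\Nor(\w)\geq\dim_{\mathcal H}\Xi-\frac{13}{7}.
\end{equation}
Moreover, a positive fraction of space lies within bounded distance of such a hypersurface.

The hypothesis holds unless the Gauss curvature of $\{\fh=1\}$ vanishes almost everywhere. We verify it for all isotropic media and for Poisson inclusions with an arbitrary smooth profile (Corollary \ref{c.continuum}). For these media the question is thus settled in every dimension $d\geq3$. For the lattice ferromagnet we know of no proof of the curvature condition, so that there our answer is conditional (Corollary \ref{c.lattice}).

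The reason behind \eqref{intro:main} is a count. Suppose that the minimizer with planar boundary data in $Q_n$ deviates from the plane by $n^\zeta$. Then it passes close to a given point with probability of order $n^{-\zeta}$, so that a fixed direction should produce nothing in the limit. However, planes whose normals differ by more than $n^{\zeta-1}$ lead to different surfaces, which leaves us with $n^{(d-1)(1-\zeta)}$ attempts. Hence some direction, depending on $\w$, should succeed when
\begin{equation}\label{intro:count}
d-1>\frac{\zeta}{1-\zeta}.
\end{equation}
For $d=2$ and the conjectured value $\zeta=2/3$ this inequality fails, which is essentially Newman's heuristic argument against doubly infinite geodesics (see \cite[Chapter 4]{ADH}). For $d=3$ it requires $\zeta<2/3$.

The proof has two parts. In the first we show that in a curved direction every $\zeta>13/20$ is admissible, at all scales and at most points of the surface. As in the work of Kesten \cite{Ke} and Alexander \cite{Al} on geodesics, we combine a concentration inequality with a count of coarse-grained configurations. As in Newman and Piza \cite{NP}, curvature then turns an energy estimate into a geometric one. In dimension three, one application of this scheme only reaches the critical exponent $2/3$. We pass below it by applying the scheme a second time, with flat cells adapted to the information gained in the first step.

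In the second part we view the minimizers as a family of H\"older graphs, one for each slope and offset, and we estimate their pairwise intersections as in C\'ordoba's $L^2$-argument for the Kakeya problem \cite{Co}. The model is the theorem of Marstrand \cite{Ma} and Falconer \cite{Fa} that for $d\geq3$ a set containing a hyperplane in every direction has positive measure, a statement which is false in the plane. No independence between different directions is needed.

\medskip

{\bf Structure of the paper.} Section \ref{s.prelim} fixes the notation and recalls the tools we use. Section \ref{s.results} contains the assumptions, the main theorem, and its corollaries. In Section \ref{s.cell} we study a penalized cell problem, which in Section \ref{s.flat} is used to prove the flatness estimate, Proposition \ref{p.flat}. Theorem \ref{thm.main} is proven in Section \ref{s.entire} and the corollaries in Section \ref{s.examples}. Measurability is discussed in the Appendix.

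\section{Notation and preliminaries}\label{s.prelim}

\subsection{General notation}
The dimension $d\geq3$ is fixed, and we write $x=(x',x_d)\in\R^{d-1}\times\R$. Open balls in $\R^d$ and $\R^{d-1}$ are denoted by $B_\rho(x)$ and $B'_\rho(x')$; the centre is omitted when it is the origin. We set $Q_n:=(-n,n)^d$, $Q_n':=(-n,n)^{d-1}$, $Y_k:=(0,k)^d$, and $\ell_\xi(x):=\xi\cdot x$. A \emph{box} is a set $R=\prod_i(a_i,b_i)$ with integers $a_i<b_i$, and
\[
R^+:=\prod_i(a_i-1,b_i+1),\qquad L(R):=R^+\setminus\ol R.
\]
A \emph{dyadic} number is one of $1,2,4,\dots$.

For $\nu\in\Sph$ and $\eta\in\R^d$ we put
\[
q_\nu(\eta):=|\eta|-\eta\cdot\nu,\qquad \eta^\perp:=\eta-(\eta\cdot\nu)\nu .
\]
The function $q_\nu$ is convex, positively one-homogeneous and nonnegative, and it vanishes exactly on the nonnegative multiples of $\nu$. Moreover
\begin{equation}\label{eq:perp}
|\eta^\perp|^2\leq2|\eta|\,q_\nu(\eta).
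\end{equation}

The constants $c,C>0$ may change at each occurrence. They depend only on $d$, on the constants in Assumption \ref{a.1}, and on parameters which are declared to be fixed.

\subsection{BV-functions}
We use the notation of \cite{AFP}. Let $g:\R^d\times\R^d\to[0,+\infty)$ be lower semicontinuous and such that $g(x,\cdot)$ is a norm, comparable to the Euclidean one uniformly in $x$. For a vector measure $\lambda$ and a Borel set $B$ let $J(\lambda,B):=\int_Bg(x,\mathrm d\lambda/\mathrm d|\lambda|)\dd|\lambda|$. Then $J(\cdot,B)$ is subadditive and one-homogeneous, and the coarea formula
\begin{equation}\label{eq:coarea}
J(\D u,B)=\int_\R J(\D\chi_{\{u>t\}},B)\dd t
\end{equation}
holds for $u\in BV_{\rm loc}(\R^d)$. If $A$ is open, then $u\mapsto J(\D u,A)$ is lower semicontinuous with respect to $L^1_{\rm loc}$-convergence, by Reshetnyak's Theorem \cite[Theorem 2.38]{AFP}.

For $u\in BV_{\rm loc}(\R^d)$ and an integer $k\geq1$ we define the local average
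\begin{equation}\label{eq:average}
u_k(x):=k^{-d}\int_{x+Y_k}u\dd y,\qquad\text{so that}\qquad\nabla u_k(x)=k^{-d}\,\D u(x+Y_k)\quad\text{for a.e. }x.
\end{equation}

\subsection{Concentration and Hausdorff dimension}
We use the following form of Talagrand's inequality \cite{Ta}; see \cite[Corollary 4.7]{Le}.

\begin{theorem}[Talagrand]\label{thm.talagrand}
Let $Z$ be a measurable function on a finite product of probability spaces and let $\sigma>0$. Assume that for every point $\w$ there are numbers $c_i\geq0$, depending on $\w$, such that $\sum_ic_i^2\leq\sigma^2$ and
\[
Z(\tilde\w)\leq Z(\w)+\sum_{i:\,\tilde\w_i\neq\w_i}c_i\qquad\text{for every }\tilde\w .
\]
Then $\P(|Z-\E[Z]|\geq s)\leq C\exp(-cs^2/\sigma^2)$ for all $s>0$, with absolute constants $c,C$.
\end{theorem}

We also recall from \cite[Chapter 8]{Mat} that a compact set $K$ with $\dim_{\mathcal H}K>s>0$ carries a probability measure $\varrho$ with $\iint|x-y|^{-s}\dd\varrho\dd\varrho<+\infty$. Conversely, a compact set carrying such a measure has dimension at least $s$.

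\section{Setting of the problem and statement of the main result}\label{s.results}

Let $\Omega=\Omega_0^{\Z^d}$, where $\Omega_0$ is a probability space. We denote by $\P$ the product measure, by $\F_0$ the product $\sigma$-algebra, and by $\F$ its completion. The shifts $(\tau_z\w)_y:=\w_{y+z}$, $z\in\Z^d$, form an ergodic group-action. Poisson point processes and white noise are of this form, with $\w_z$ describing the restriction to $z+[0,1)^d$.

\begin{assumption}[Admissible integrands]\label{a.1}
The function $f:\Omega\times\R^d\times\R^d\to[0,+\infty)$ is measurable with respect to the product of $\F_0$ and the Borel $\sigma$-algebras. There are constants $0<\alpha\leq\beta$ and $r_0>0$ such that for all $\w,x,\xi$:
\begin{itemize}
\item[(A1)] (lower semicontinuity) $f(\w,\cdot,\cdot)$ is lower semicontinuous and $f(\w,x,\cdot)$ is a norm;
\item[(A2)] (linear growth) $\alpha|\xi|\leq f(\w,x,\xi)\leq\beta|\xi|$;
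\item[(A3)] (stationarity) $f(\tau_z\w,x,\xi)=f(\w,x+z,\xi)$ for every $z\in\Z^d$;
\item[(A4)] (locality) $f(\w,x,\xi)$ depends on $\w$ only through the $\w_z$ with $|z-x|\leq r_0$.
\end{itemize}
\end{assumption}

We write $F(\w)(u,B)$ for the right-hand side of \eqref{intro:F} with $\e=1$ and $A=B$ a Borel set. For a bounded open Lipschitz set $A$ and $v\in BV_{\rm loc}(\R^d)$ let
\[
\mu(\w,v,A):=\inf\big\{F(\w)(w,\ol A):\ w\in BV_{\rm loc}(\R^d),\ w=v\text{ a.e. in }\R^d\setminus A\big\}.
\]
The infimum is attained. If $v$ takes values in $\{0,1\}$, then by \eqref{eq:coarea} it is attained at a function with the same property.

Adding competitors shows that $\mu(\w,\ell_\xi,A)\leq\sum_i\mu(\w,\ell_\xi,A_i)+\beta|\xi|\,|A\setminus\bigcup_iA_i|$ for disjoint sets $A_i\subset A$. Hence, by the usual tiling argument, the limit
\begin{equation}\label{eq:fhom}
\fh(\xi):=\lim_{n\to+\infty}\frac{\E[\mu(\cdot,\ell_\xi,nA)]}{|nA|}
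\end{equation}
exists for every parallelepiped $A$ and does not depend on $A$. It is a norm satisfying $\alpha|\xi|\leq\fh(\xi)\leq\beta|\xi|$.

\begin{definition}[Entire minimizers]\label{def:entire}
A function $u\in BV_{\rm loc}(\R^d)$ is \emph{minimal in $A$} if $F(\w)(u,\ol A)=\mu(\w,u,A)$. It is an \emph{entire minimizer} of $F(\w)$ if it is minimal in $Q_n$ for every $n$. A function $u:\R^d\to\{0,1\}$ has \emph{asymptotic normal} $\nu\in\Sph$ if
\[
u(\rho\,\cdot)\to\chi_{\{x\cdot\nu>0\}}\quad\text{in }L^1_{\rm loc}(\R^d)\text{ as }\rho\to+\infty .
\]
We denote by $\Nor(\w)$ the set of asymptotic normals of $\{0,1\}$-valued entire minimizers of $F(\w)$.
\end{definition}

\begin{definition}[Curved directions]\label{def:curved}
For $\kappa>0$ let $\Xi_\kappa$ be the set of $\nu\in\Sph$ for which there is $p\in\R^d$ with
\begin{equation}\label{eq:curved}
\fh(\nu)=p\cdot\nu\qquad\text{and}\qquad\fh(\eta)\geq p\cdot\eta+\kappa\,q_\nu(\eta)\quad\text{for every }\eta\in\R^d.
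\end{equation}
The sets $\Xi_\kappa$ are compact, and we set $\Xi:=\bigcup_{\kappa>0}\Xi_\kappa$.
\end{definition}

Condition \eqref{eq:curved} says that the Wulff shape $\partial\fh(0)$ contains the ball $B_\kappa(p-\kappa\nu)$, which touches its boundary at $p$. The following is the main result of this paper.

\begin{theorem}[Existence of entire minimizers]\label{thm.main}
Let $d\geq3$ and let $f$ satisfy Assumption \ref{a.1}. Let $K\subset\Xi$ be a countable union of compact sets, for instance $K=\Xi$, and assume that $\dim_{\mathcal H}K>13/7$. Then there is $M>0$ such that almost surely the following holds:
\begin{enumerate}
\item[i.] (Asymptotic normals) $\dim_{\mathcal H}(\Nor(\w)\cap K)\geq\dim_{\mathcal H}K-13/7$. In particular, $F(\w)$ has uncountably many non-constant entire minimizers with values in $\{0,1\}$.
\item[ii.] (Positive density) The points $z\in\Z^d$ for which some $\{0,1\}$-valued entire minimizer of $F(\w)$ is non-constant in $B_M(z)$ form a set of positive lower density.
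\end{enumerate}
\end{theorem}

\begin{remark}[The curvature condition]\label{r.curvature}
By Alexandrov's Theorem, $\fh$ has a second order Taylor expansion at $\Hd$-a.e. $\nu\in\Sph$. If the Hessian at such a point is positive definite on $\nu^\perp$, then $\nu\in\Xi$. Indeed, $g(\eta):=\fh(\eta)-\nabla\fh(\nu)\cdot\eta$ is nonnegative and is bounded from below by a positive multiple of $q_\nu$ near $\nu$. Since $\{g=0\}$ is a convex cone and $g(-\nu)>0$, the function $g$ has no other zero on $\Sph$, and \eqref{eq:curved} follows by compactness. Thus $\dim_{\mathcal H}\Xi=d-1>13/7$, unless the Gauss curvature of $\{\fh=1\}$ vanishes almost everywhere.
\end{remark}

We call $f$ \emph{isotropic} if for every rotation $O$ there is a measure-preserving map $\Phi:\Omega\to\Omega$ with $f(\Phi\w,x,\xi)=f(\w,Ox,O\xi)$. An example is $a(\w,x)|\xi|$, where $a=\alpha$ on the union of the closed unit balls centred at the points of a Poisson process and $a=\beta$ elsewhere.

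\begin{corollary}[Continuum media]\label{c.continuum}
Let $d\geq3$.
\begin{enumerate}
\item[a)] If $f$ satisfies Assumption \ref{a.1} and is isotropic, then almost surely
\[
\dim_{\mathcal H}(\Nor(\w)\cap U)\geq d-\frac{20}{7}
\]
for every nonempty relatively open set $U\subset\Sph$.
\item[b)] Let $\varphi\in C^2(\R^d,[\alpha,\beta])$ be equal to $\beta$ outside a ball, let $\w$ be a homogeneous Poisson process, and let $f(\w,x,\xi)=\min_{y\in\w}\varphi(x-y)\,|\xi|$. Then almost surely $\dim_{\mathcal H}\Nor(\w)\geq d-20/7$.
\end{enumerate}
\end{corollary}

Next, let $J_{zz'}\in[\alpha,\beta]$ be i.i.d. couplings on the edges of $\Z^d$. A \emph{ground configuration} is a map $s:\Z^d\to\{-1,1\}$ whose formal energy $-\sum J_{zz'}s_zs_{z'}$ cannot be lowered by changing finitely many values. The \emph{surface tension} of this model is defined as in \eqref{intro:fhom}, with the energy $\sum J_{zz'}|u(z)-u(z')|$ of functions $u:\Z^d\to\R$.

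\begin{corollary}[Disordered ferromagnet]\label{c.lattice}
Let $d\geq3$. If the curved directions of the surface tension form a set of Hausdorff dimension larger than $13/7$, then almost surely there are uncountably many non-constant ground configurations.
\end{corollary}

\begin{remark}[Limitations]
The number $13/7$ is $\zeta/(1-\zeta)$ for $\zeta=13/20$, and we do not claim that it is optimal. In contrast with \cite{RZ}, we do not treat unbounded weights. Finally, Theorem \ref{thm.main} makes no assertion about a prescribed direction: for $d=3$ one expects that a fixed $\nu$ almost surely does not belong to $\Nor(\w)$.
\end{remark}

\section{A penalized cell problem}\label{s.cell}

It is convenient to impose boundary conditions by a penalization in a layer of unit thickness. For a box $R$ and $v\in L^1(L(R))$ we set
\[
m(\w,v,R):=\inf_{w\in BV(R^+)}\Big\{F(\w)(w,R^+)+\beta\sqrt d\int_{L(R)}|w-v|\dx\Big\}
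\]
and $\mb(v,R):=\E[m(\cdot,v,R)]$. Note that $\mb$ is a deterministic functional of $v$. When we evaluate it at a function which depends on $\w$, the expectation does not act on that function. By stationarity, $\mb(v,z+R)=\mb(v(z+\cdot),R)$ for $z\in\Z^d$.

\begin{lemma}[Elementary properties]\label{l.elementary}
Let $R$ be a box.
\begin{enumerate}
\item[a)] The functionals $m(\w,\cdot,R)$ and $\mb(\cdot,R)$ are subadditive, positively one-homogeneous, and $\beta\sqrt d$-Lipschitz on $L^1(L(R))$. They do not change when a constant is added to $v$.
\item[b)] $\int_\R m(\w,\chi_{\{v>t\}},R)\dd t\leq m(\w,v,R)$.
\item[c)] For $v\in BV_{\rm loc}(\R^d)$ we have $m(\w,v,R)\leq F(\w)(v,R^+)$ and
\begin{align*}
m(\w,v,R)&\leq\mu(\w,v,R)+\beta|\D v|(L(R)),\\
\mu(\w,v,R^+)&\leq m(\w,v,R)+\beta|\D v|(\ol{R^+}\setminus\ol R).
\end{align*}
In particular, $k^{-d}\,\mb(\ell_\xi,Y_k)\to\fh(\xi)$ as $k\to+\infty$.
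\end{enumerate}
\end{lemma}

\begin{proof}
Part a) and the first two inequalities in c) follow from the definitions. Part b) follows from \eqref{eq:coarea} and the identity $|w-v|=\int_\R|\chi_{\{w>t\}}-\chi_{\{v>t\}}|\dd t$.

For the last inequality, let $w\in BV(R^+)$ and let $R^s$ be the set of points at $\ell^\infty$-distance less than $s$ from $R$. By Fubini's Theorem there is $s\in(0,1)$ such that $|\D w|$ and $|\D v|$ do not charge $\partial R^s$ and the traces satisfy $\int_{\partial R^s}|w-v|\dd\Hd\leq\int_{L(R)}|w-v|\dx$. It suffices to test $\mu(\w,v,R^+)$ with the function equal to $w$ in $R^s$ and to $v$ elsewhere.
\end{proof}

The next lemma bounds the mean energy from below for arbitrary boundary data. Such data cannot be tiled, so we superpose all their translates instead.

\begin{lemma}[Lower bound in expectation]\label{l.lower}
Let $R$ be a box with sides at most $k$, and let $v\in BV(R^+)$ with $0\leq v\leq1$. Then
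\[
\fh(\D v(\ol R))\leq\mb(v,R)+C|\D v|(L(R))+Ck^{d-2}.
\]
\end{lemma}

\begin{proof}
Let $\varphi(x):=\prod_i\varphi_i(x_i)$, where $\varphi_i$ is continuous, equals $1$ on $[a_i,b_i]$, vanishes outside $(a_i-1,b_i+1)$, and is affine on the two remaining intervals. Set
\[
\eta:=\int_{R^+}\varphi\dd\D v=-\int_{L(R)}v\nabla\varphi\dx,\qquad g(x):=\eta+\sum_{z\in\Z^d}(v\nabla\varphi)(x-z).
\]
Then $|\eta-\D v(\ol R)|\leq|\D v|(L(R))$, and $g$ is $\Z^d$-periodic. Up to a null set, $L(R)$ is a union of unit lattice cubes $Y$, and
\[
\int_{Y_1}|g|\dx\leq\sum_{Y\subset L(R)}\int_Y\Big|v\nabla\varphi-\int_Yv\nabla\varphi\dd y\Big|\dx .
\]
If $Y$ shares a facet with $R$, then $\nabla\varphi$ is constant on $Y$, and by Poincar\'e's Inequality the corresponding term is at most $C|\D v|(Y)$. There are at most $Ck^{d-2}$ other cubes, and each of them contributes at most $C$. Thus
\begin{equation}\label{eq:g}
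\int_{Y_1}|g|\dx\leq C|\D v|(L(R))+Ck^{d-2}.
\end{equation}

Fix $\w$ and a large integer $N$. For every $z\in\Z^d$ with $z+R^+\subset Q_N$ write $\varphi^z:=\varphi(\cdot-z)$ and $v^z:=v(\cdot-z)$, and let $w^z$ be a minimizer for $m(\w,v^z,z+R)$. The function $W:=\ell_\eta+\sum_z\varphi^zw^z$ equals $\ell_\eta$ outside $Q_N$, and
\[
\D W=\sum_z\big(\varphi^z\D w^z+(w^z-v^z)\nabla\varphi^z\dx\big)+\Big(\eta+\sum_zv^z\nabla\varphi^z\Big)\dx .
\]
The last bracket is bounded independently of $N$, and it coincides with $g$ at the points of $Q_N$ whose distance from $\partial Q_N$ exceeds $k+2$. Since $0\leq\varphi\leq1$ and $|\nabla\varphi|\leq\sqrt d$, the subadditivity of the energy gives
\[
\mu(\w,\ell_\eta,Q_N)\leq\sum_zm(\w,v^z,z+R)+\beta|Q_N|\int_{Y_1}|g|\dx+O(N^{d-1}).
\]
Taking expectations, dividing by $|Q_N|$, and letting $N\to+\infty$, we obtain $\fh(\eta)\leq\mb(v,R)+\beta\int_{Y_1}|g|\dx$. The claim follows from \eqref{eq:g}.
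\end{proof}

\begin{lemma}[Concentration]\label{l.concentration}
Let $\A$ be a finite, nonempty family of pairwise disjoint boxes with sides at most $k$, and let $v_R:L(R)\to[0,1]$, $R\in\A$, be given. Then $Z(\w):=\sum_{R\in\A}m(\w,v_R,R)$ satisfies
\[
\P(|Z-\E[Z]|\geq s)\leq C\exp\Big(-\frac{c\,s^2}{k^{d-1}\#\A}\Big)\qquad\text{for all }s>0.
\]
\end{lemma}

\begin{proof}
Fix $\w$ and let $w_R$ be a minimizer for $m(\w,v_R,R)$. By truncation we may assume that $0\leq w_R\leq1$. Comparison with the zero function gives $|\D w_R|(R^+)\leq Ck^{d-1}$. Comparison with the function obtained by setting $w_R$ to zero in $B_{r_0+1}(z)$ gives $|\D w_R|(R^+\cap B_{r_0+1}(z))\leq C$ for every $z\in\Z^d$. Each of these balls meets a bounded number of the sets $R^+$. Hence the numbers
\[
c_z:=\beta\sum_{R\in\A}|\D w_R|(R^+\cap B_{r_0+1}(z))
\]
satisfy $c_z\leq C$ and $\sum_zc_z^2\leq C\sum_zc_z\leq Ck^{d-1}\#\A$. Testing $m(\tilde\w,v_R,R)$ with $w_R$ and using (A2) and (A4), we find $Z(\tilde\w)\leq Z(\w)+\sum_{z:\,\tilde\w_z\neq\w_z}c_z$. We conclude by Theorem \ref{thm.talagrand}.
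\end{proof}

We now turn to planar boundary data. A half-space $H=\{x\cdot\nu>t\}$, with $\nu\in\Sph$, is called \emph{central} (for $Q_n$) if $|t|\leq n/(10d)$. In this case the areas $A_j:=\Hd(\partial H\cap Q_j)$ satisfy
\begin{equation}\label{eq:area}
cn^{d-1}\leq A_n\leq Cn^{d-1},\qquad A_{n+k}-A_{n-k}\leq Ckn^{d-2}\quad\text{for }1\leq k\leq n/2.
\end{equation}
The second estimate follows by dilating $Q_{n-k}$ about the point $t\nu$. We denote the error in the cell formula by
\[
\e_k(\nu):=\big(k^{-d}\,\mb(\ell_\nu,Y_k)-\fh(\nu)\big)^+,
\]
which tends to zero by Lemma \ref{l.elementary}.

\begin{lemma}[Choice of the boundary datum]\label{l.datum}
For every $\nu\in\Sph$ and $n\geq4$ there is a deterministic central half-space $H=\{x\cdot\nu>t\}$ such that, with probability at least $1-n^{-3d}$,
\[
\mu(\w,\chi_H,Q_n)\leq\fh(\nu)A_n+C\big(\e_{2n-2}(\nu)+n^{-1}\sqrt{\log n}\,\big)n^{d-1}.
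\]
\end{lemma}

\begin{proof}
Let $R:=Q_{n-1}$, which is a translate of $Y_{2n-2}$, and let $v_t:=\chi_{\{x\cdot\nu>t\}}$. By Lemma \ref{l.lower},
\[
\Delta(t):=\mb(v_t,R)-\fh(\nu)|\D v_t|(\ol R)+C|\D v_t|(L(R))+Cn^{d-2}\geq0
\]
for a suitable $C$. Lemma \ref{l.elementary} b) and the coarea formula give
\[
\int_{-\sqrt d\,n}^{\sqrt d\,n}\Delta(t)\dd t\leq\e_{2n-2}(\nu)|R|+Cn^{d-1}.
\]
Hence $\Delta(t)\leq C(\e_{2n-2}(\nu)+n^{-1})n^{d-1}$ for some $|t|\leq n/(10d)$. For this $t$, Lemma \ref{l.concentration} shows that $m(\w,v_t,R)\leq\mb(v_t,R)+Cn^{(d-1)/2}\sqrt{\log n}$ with the required probability. Since $(d-1)/2\leq d-2$, the claim follows from Lemma \ref{l.elementary} c) and \eqref{eq:area}.
\end{proof}

The deterministic properties of minimizers which we need are collected in the following class. Given a central half-space $H$, let $\U(n,H)$ be the set of all $u\in BV_{\rm loc}(\R^d,\{0,1\})$ such that:
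\begin{itemize}
\item[(U1)] $u=\chi_H$ a.e. outside $Q_n$, and $|\D u|(\ol{Q_n})\leq C_0n^{d-1}$;
\item[(U2)] for all $y\in\Z^d$ and all integers $1\leq k\leq n$, at most $C_0(n/k)^{d-1}$ of the cubes $Y=y+kz+Y_k$, $z\in\Z^d$, meet $Q_n$ and satisfy $Y^+\cap\supp|\D u|\neq\emptyset$.
\end{itemize}
The constant $C_0=C_0(d,\alpha,\beta)$ is fixed by the next lemma.

\begin{lemma}[Density estimates]\label{l.density}
\leavevmode
\begin{enumerate}
\item[a)] Let $u=\chi_S$ be minimal in $A$ and let $B_\rho(x)\subset A$. Then $|\D u|(B_\rho(x))\leq C\rho^{d-1}$. If $x\in\supp|\D u|$, then both $S\cap B_\rho(x)$ and $B_\rho(x)\setminus S$ have measure at least $c\rho^d$.
\item[b)] Let $H$ be central for $Q_n$ and let $n_0\leq n$. Every $\{0,1\}$-valued minimizer for $\mu(\w,\chi_H,Q_{n_0})$ belongs to $\U(n,H)$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) Let $V(s):=|S\cap B_s(x)|$. Comparison with $S\setminus B_s(x)$ gives $\alpha|\D u|(B_s(x))\leq\beta V'(s)$ for a.e. $s<\rho$, which proves the upper bound. By the isoperimetric inequality it also gives $V^{(d-1)/d}\leq CV'$. If $x\in\supp|\D u|$, then $V(s)>0$ for all $s>0$, and thus $V(\rho)\geq c\rho^d$. The complement is treated by comparison with $S\cup B_s(x)$.

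b) Property (U1) follows by comparison with $\chi_H$. To prove (U2), let $u=\chi_S$, let $x\in\supp|\D u|$, and assume that $B_k(x)$ does not meet $\partial H$; say $B_k(x)\cap H=\emptyset$. Then $S\setminus B_s(x)$ is a competitor for $s<k$, and as above $|S\cap B_k(x)|\geq ck^d$. We also have $|B_k(x)\setminus S|\geq ck^d$. This follows from a) if $B_{k/2}(x)\subset Q_{n_0}$, and otherwise from $|B_k(x)\setminus Q_{n_0}|\geq ck^d$. By the relative isoperimetric inequality,
\[
|\D u|(B_k(x)\cap\ol{Q_n})=|\D u|(B_k(x))\geq ck^{d-1}.
\]
Together with (U1), this bounds the number of cubes in (U2) whose distance from $\partial H$ exceeds $Ck$. At most $C(n/k)^{d-1}$ other cubes meet $Q_n$.
\end{proof}

\section{Flatness of minimizers}\label{s.flat}

In this section we prove that in a curved direction the minimizers with planar boundary data are flat at every scale, in an averaged sense.

Let $n\geq4$ and let $H=\{x\cdot\nu>t\}$ be central. For $2\leq k\leq n$ and $y\in I_k:=\{0,\dots,k-1\}^d$ we denote by $\mathcal R_y$ the family of all nonempty boxes $(y+kz+Y_k)\cap Q_n$, $z\in\Z^d$. The central quantity is the deterministic functional
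\[
G_k(u):=k^{-d}\sum_{y\in I_k}\sum_{R\in\mathcal R_y}\mb(u,R).
\]
Let $\Sigma_y$ be the set of points at distance at most one from the hyperplanes $\{x_i\in y_i+k\Z\}$, $i=1,\dots,d$. We note that $L(R)\cap\ol{Q_n}\subset\Sigma_y$ for $R\in\mathcal R_y$, and that every point lies in at most $3^d$ of the sets $R^+$. A given point belongs to $\Sigma_y$ for at most a fraction $3d/k$ of all $y\in I_k$. Hence, by (U1) and \eqref{eq:area}, for $u\in\U(n,H)$ the numbers
\[
b_y:=|\D u|(\Sigma_y\cap\ol{Q_n})+|\D u|(L(Q_n))
\]
satisfy
\begin{equation}\label{eq:by}
k^{-d}\sum_{y\in I_k}b_y\leq Ck^{-1}n^{d-1}.
\end{equation}

For integers $1\leq h\leq r\leq k$ we fix an open rectangular parallelepiped $T_0$ centred at the origin, with one side of length $h$ parallel to $\nu$ and $d-1$ sides of length $r$. We cover $\R^d$, up to a null set, by a grid of translates of $T_0$, which we call \emph{tiles}. Two tiles are \emph{adjacent} if they share a facet. The oscillation of $u$ on the scale of a tile is measured by
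\[
\vartheta_{r,h}(u):=1+\frac{1}{hn^{d-1}}\,\sup_{a\in4T_0}\int_{Q_{2dn}}|u(x+a)-u(x)|\dx .
\]

\begin{proposition}[Coarse graining]\label{p.coarse}
With probability at least $1-n^{-3d}$, for every $u\in\U(n,H)$ and all integers $1\leq h\leq r\leq k\leq n$ with $k\geq2$,
\begin{equation}\label{eq:coarse}
G_k(u)\leq F(\w)(u,\ol{Q_n})+C\,\vartheta_{r,h}(u)\sqrt{\log k}\,\Big(\frac hk+\frac1{\sqrt{kr}}\Big)n^{d-1}.
\end{equation}
\end{proposition}

\begin{proof}
We divide the proof into three steps.

\medskip

\textbf{Step 1:} \emph{A uniform concentration estimate.}

\smallskip

Fix $k,r,h$ and $y\in I_k$. We call a family $\A\subset\mathcal R_y$ \emph{sparse} if, for every $i\geq0$ with $2^ik\leq n$, its members are contained in at most $C_0(n/2^ik)^{d-1}$ cubes of the form $y+2^ikz+Y_{2^ik}$. We choose these cubes one generation at a time, starting from the largest, where only a bounded number of them meet $Q_n$. Each cube has $2^d$ children, so the number of sparse families is at most
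\begin{equation}\label{eq:sparse}
C\prod_{i\geq0}2^{\,2^dC_0(n/2^ik)^{d-1}}\leq\exp\big(C(n/k)^{d-1}\big).
\end{equation}

A \emph{pattern} $\mathfrak p$ consists of a sparse family $\A$ and, for each $R\in\A$, of a labelling by $0$ and $1$ of the tiles which meet $L(R)\cap Q_n$. Let $v_R:L(R)\to\{0,1\}$ be given by this labelling in $Q_n$ and by $\chi_H$ outside $Q_n$. Let $N_R$ be the number of pairs of adjacent tiles with different labels in the labelling attached to $R$. We set
\[
N(\mathfrak p):=\sum_{R\in\A}N_R,\qquad Z_{\mathfrak p}(\w):=\sum_{R\in\A}m(\w,v_R,R).
\]
The set $L(R)\cap Q_n$ is a union of at most $2d$ open convex sets, and the tiles meeting an open convex set are connected under adjacency. Therefore the labelling attached to $R$ is determined by $2d$ binary choices and by the set of its $N_R$ discordant pairs. These are chosen among at most $Ck^d$ pairs. For $\Lambda$ sufficiently large, depending only on $d$, it follows that
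\begin{equation}\label{eq:kraft}
\sum_{\text{labellings for }R}k^{-\Lambda N_R}\leq2^{2d}(1+k^{-\Lambda})^{Ck^d}\leq2^{2d+1}.
\end{equation}

Since $\#\A\leq C_0(n/k)^{d-1}$, Lemma \ref{l.concentration} provides $C_1=C_1(\Lambda)$ such that the inequality
\begin{equation}\label{eq:uniform}
\E[Z_{\mathfrak p}]\leq Z_{\mathfrak p}(\w)+C_1\sqrt{n^{d-1}\big((n/k)^{d-1}+N(\mathfrak p)\big)\log k}
\end{equation}
fails with probability at most $k^{-\Lambda((n/k)^{d-1}+N(\mathfrak p))}$. By \eqref{eq:sparse} and \eqref{eq:kraft}, it fails for some pattern with probability at most
\[
\exp\big((C-\Lambda\log k)(n/k)^{d-1}\big).
\]
We have $(n/k)^{d-1}\log k\geq\frac12\log n$, and there are at most $n^{d+3}$ choices of $(k,r,h,y)$. Hence we can fix $\Lambda$ so large that, with probability at least $1-n^{-3d}$, inequality \eqref{eq:uniform} holds for all these choices and all patterns. From now on $\w$ belongs to this event.

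\medskip

\textbf{Step 2:} \emph{The pattern of a function $u\in\U(n,H)$.}

\smallskip

For a tile $T$ let $t_T$ be the mean value of $u$ on $T$. We define $v:=1$ on $T$ if $t_T\geq1/2$, and $v:=0$ on $T$ otherwise. For two tiles let
\[
X(T,\tilde T):=\frac1{|T_0|}\int_T\int_{\tilde T}|u(x)-u(\tilde x)|\dd\tilde x\dx=|T_0|\big(t_T(1-t_{\tilde T})+t_{\tilde T}(1-t_T)\big).
\]
Then $X(T,T)\geq\int_T|u-v|\dx$, and $X(T,\tilde T)\geq|T_0|/2$ whenever $v$ has different values on $T$ and $\tilde T$.

Write $\vartheta:=\vartheta_{r,h}(u)$. If $\tilde T$ is equal or adjacent to $T$, then $\tilde T\subset x+4T_0$ for every $x\in T$. Hence the sum of $X(T,\tilde T)$ over all such pairs with $T\cap Q_n\neq\emptyset$ is at most $4^d\vartheta hn^{d-1}$. Denote by $N$ the number of pairs of adjacent tiles meeting $Q_n$ on which $v$ has different values. We obtain
\begin{equation}\label{eq:tiles}
\int_{Q_n}|u-v|\dx\leq C\vartheta hn^{d-1},\qquad N\leq C\vartheta\,(n/r)^{d-1}.
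\end{equation}

For $y\in I_k$ let $\A_y$ consist of those $R\in\mathcal R_y$ for which $R^+$ meets $\supp|\D u|$. This family is sparse by (U2), and $\mb(u,R)=0$ for the other boxes. Labelling the tiles by $v$ we obtain a pattern $\mathfrak p_y$. A given tile meets a bounded number of the sets $L(R)\cap Q_n$, $R\in\mathcal R_y$. It meets none of them unless it meets $\Sigma_y$, which happens for at most a fraction $Cr/k$ of all $y$. Since $d\geq3$, from \eqref{eq:tiles} we infer
\begin{equation}\label{eq:Ny}
k^{-d}\sum_{y\in I_k}N(\mathfrak p_y)\leq C\,\frac rk\,N\leq C\vartheta\,\frac{n^{d-1}}{kr},\qquad(n/k)^{d-1}\leq\frac{n^{d-1}}{kr}.
\end{equation}

\medskip

\textbf{Step 3:} \emph{Conclusion.}

\smallskip

Let $d_y:=\int_{\Sigma_y\cap Q_n}|u-v|\dx$. Since $v_R=u$ outside $Q_n$, Lemma \ref{l.elementary} gives
\begin{gather*}
\sum_{R\in\mathcal R_y}\mb(u,R)\leq\E[Z_{\mathfrak p}]\big|_{\mathfrak p=\mathfrak p_y}+Cd_y,\\
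Z_{\mathfrak p_y}(\w)\leq\sum_{R\in\A_y}F(\w)(u,R^+)+Cd_y\leq F(\w)(u,\ol{Q_n})+Cb_y+Cd_y .
\end{gather*}
In the last step we used that a point of $\ol{Q_n}\setminus\Sigma_y$ lies in only one of the sets $R^+$. We combine these estimates with \eqref{eq:uniform} and average over $y$. By \eqref{eq:by} and \eqref{eq:tiles}, the average of $b_y+d_y$ is at most $C\vartheta hn^{d-1}/k$. By \eqref{eq:Ny} and Jensen's Inequality, the average of the square root in \eqref{eq:uniform} is at most $Cn^{d-1}\sqrt{\vartheta\log k/(kr)}$. As $\vartheta\geq1$, this proves \eqref{eq:coarse}.
\end{proof}

For the rest of this section we fix $\kappa>0$ and assume that $\nu\in\Xi_\kappa$. In such a direction the functional $G_k$ controls the tilt of the interface at scale $k$.

\begin{lemma}[Tilt estimate]\label{l.tilt}
For every $u\in\U(n,H)$ and $2\leq k\leq n$,
\[
\kappa\int_{\R^d}q_\nu(\nabla u_k)\dx\leq G_k(u)-\fh(\nu)A_n+Ck^{-1}n^{d-1}.
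\]
\end{lemma}

\begin{proof}
Let $\lambda$ be the restriction of $\D u$ to $\ol{Q_n}$. Since $u-\chi_H$ vanishes outside $Q_n$, we have $\lambda(\R^d)=A_n\nu$. Fix $y\in I_k$ and $a\in[0,1)^d$ such that $|\D u|$ does not charge the boundaries of the cubes $Y=a+y+kz+Y_k$, $z\in\Z^d$; this holds for a.e. $a$.

To each such cube we associate the box $R=(Y-a)\cap Q_n$, which may be empty. The sets $Y\cap\ol{Q_n}$ and $\ol R$ differ only within $\Sigma_y$, whence $\sum_Y|\lambda(Y)-\D u(\ol R)|\leq Cb_y$. We apply Lemma \ref{l.lower} to the boxes for which $R^+$ meets $\supp|\D u|$. By (U2) there are at most $C_0(n/k)^{d-1}$ of them, so that
\[
\sum_Y\fh(\lambda(Y))\leq\sum_{R\in\mathcal R_y}\mb(u,R)+Cb_y+Ck^{-1}n^{d-1}.
\]
On the other hand, $\D u(Y)-\lambda(Y)$ is a nonnegative multiple of $\nu$, and thus $q_\nu(\D u(Y))\leq q_\nu(\lambda(Y))$. Therefore \eqref{eq:curved} yields
\[
\sum_Y\fh(\lambda(Y))\geq p\cdot\lambda(\R^d)+\kappa\sum_Yq_\nu(\lambda(Y))\geq\fh(\nu)A_n+\kappa\sum_Yq_\nu(\D u(Y)).
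\]
The claim follows by averaging over $a$ and $y$, in view of \eqref{eq:average} and \eqref{eq:by}.
\end{proof}

We now apply Proposition \ref{p.coarse} twice, first with cubic tiles and then with flat ones. Set
\[
\delta(k):=k^{-7/10}\log k,\qquad\mathcal E(\w,u):=n^{1-d}\big(F(\w)(u,\ol{Q_n})-\fh(\nu)A_n\big)^+ .
\]

\begin{lemma}[Improved coarse graining]\label{l.improved}
Let $\w$ belong to the event of Proposition \ref{p.coarse} and let $u\in\U(n,H)$. If $2\leq k\leq n$ and $\mathcal E(\w,u)\leq k^{-1/5}$, then
\[
G_k(u)\leq F(\w)(u,\ol{Q_n})+C\delta(k)\,n^{d-1}.
\]
\end{lemma}

\begin{proof}
For $2\leq j\leq n$ we first use \eqref{eq:coarse} at scale $j$, with both sides of the tiles equal to $\lceil j^{1/3}\rceil$. For cubic tiles $\vartheta\leq C$, because $|\D u|(Q_{Cn})\leq Cn^{d-1}$. By Lemma \ref{l.tilt} we get
\begin{equation}\label{eq:first}
\int_{\R^d}q_\nu(\nabla u_j)\dx\leq C\big(\mathcal E(\w,u)+j^{-2/3}\sqrt{\log j}\,\big)n^{d-1}.
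\end{equation}

Now let $r:=\lceil k^{2/5}\rceil$ and $h:=\lceil k^{3/10}\rceil$, so that $2\leq h\leq r\leq k$. For $j=h$ the right-hand side of \eqref{eq:first} is at most $Ck^{-1/5}\sqrt{\log k}\,n^{d-1}$. The field $(\nabla u_h)^\perp$ vanishes outside $Q_{2n}$, and $\int_{Q_{2n}}|\nabla u_h|\dx\leq Cn^{d-1}$. Hence \eqref{eq:perp} and the Cauchy--Schwarz Inequality give
\[
\int_{\R^d}|(\nabla u_h)^\perp|\dx\leq Ck^{-1/10}(\log k)^{1/4}n^{d-1}.
\]
Every $a\in4T_0$ satisfies $|a\cdot\nu|\leq2h$ and $|a^\perp|\leq Cr$. Replacing $u$ by $u_h$, or translating it by $(a\cdot\nu)\nu$, produces an $L^1(Q_{Cn})$-error of at most $Chn^{d-1}$. Consequently
\[
\int_{Q_{2dn}}|u(x+a)-u(x)|\dx\leq Chn^{d-1}+Cr\int_{\R^d}|(\nabla u_h)^\perp|\dx\leq Ch(\log k)^{1/4}n^{d-1},
\]
that is, $\vartheta_{r,h}(u)\leq C(\log k)^{1/4}$. Both $h/k$ and $(kr)^{-1/2}$ are at most $Ck^{-7/10}$, so the claim follows from \eqref{eq:coarse}.
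\end{proof}

To apply this lemma up to the scale $k=n$ we need a rate in the cell formula. It follows from the same lemma and the convexity of $\mb$.

\begin{lemma}[Error in the cell formula]\label{l.rate}
For every $\nu\in\Xi_\kappa$ and $k\geq2$ we have $\e_k(\nu)\leq C\delta(k)$.
\end{lemma}

\begin{proof}
Fix $k$, let $n$ be large, and set $n_0:=n-k-2$. Let $H$ be the half-space given by Lemma \ref{l.datum} for $Q_{n_0}$; it is also central for $Q_n$. Choose $\w$ in the intersection of the events of that lemma and of Proposition \ref{p.coarse}, and let $u$ be a $\{0,1\}$-valued minimizer for $\mu(\w,\chi_H,Q_{n_0})$. Then $u\in\U(n,H)$ and $\mathcal E(\w,u)=o(1)$ as $n\to+\infty$. By Lemma \ref{l.improved},
\begin{equation}\label{eq:Gupper}
G_k(u)\leq\fh(\nu)A_n+(C\delta(k)+o(1))\,n^{d-1}.
\end{equation}
Let $P:=\{z\in\Z^d:z+Y_k\subset Q_n\}$ and $U(x):=\sum_{z\in P}u(z+x)$. By stationarity and subadditivity,
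\begin{equation}\label{eq:Glower}
G_k(u)\geq k^{-d}\sum_{z\in P}\mb(u(z+\cdot),Y_k)\geq k^{-d}\,\mb(U,Y_k).
\end{equation}

We claim that $U$ is almost affine on $Y_k^+$. Write $U=U^0+U^1$, where $U^0(x):=\sum_{z\in P}\chi_H(z+x)$. If $x\in Y_k^+$ and $z\in\Z^d\setminus P$, then $z+x\notin\ol{Q_{n_0}}$. Hence $U^1$ coincides on $Y_k^+$ with the periodic function $\sum_{z\in\Z^d}(u-\chi_H)(z+\cdot)$, whose variation on a unit cube is at most $Cn^{d-1}$. By Poincar\'e's Inequality, $U^1$ is within $Cn^{d-1}$ of a fixed constant in $L^1$ on each unit lattice cube in $Y_k^+$.

Next, let $\tilde Q:=P+[0,1)^d$. Counting the unit cubes cut by the hyperplane, we see that $U^0(x)$ differs from $|(\tilde Q+x)\cap H|$ by at most $Cn^{d-1}$. By \eqref{eq:area}, the gradient of this volume is $(A_n+O(kn^{d-2}))\,\nu$ for $x\in Y_k^+$. Altogether, for $n$ large there is a constant $b$ such that
\[
\int_{L(Y_k)}|U-A_n\ell_\nu-b|\dx\leq Ck^{d-1}n^{d-1}.
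\]
By Lemma \ref{l.elementary} a), it follows that $A_n\,\mb(\ell_\nu,Y_k)\leq\mb(U,Y_k)+Ck^{d-1}n^{d-1}$. We combine this with \eqref{eq:Gupper} and \eqref{eq:Glower}, divide by $A_nk^d$, and let $n\to+\infty$.
\end{proof}

\begin{proposition}[Flatness at all scales]\label{p.flat}
Let $\kappa>0$. For all sufficiently large $n$ and every $\nu\in\Xi_\kappa$ there is a deterministic central half-space $H=\{x\cdot\nu>t\}$ with the following property. With probability at least $1-2n^{-3d}$, every $\{0,1\}$-valued minimizer $u$ for $\mu(\w,\chi_H,Q_n)$ satisfies
\begin{equation}\label{eq:flat}
\int_{\R^d}q_\nu(\nabla u_k)\dx\leq C\delta(k)\,n^{d-1}\qquad\text{for all }2\leq k\leq n.
\end{equation}
The constant $C$ and the threshold for $n$ do not depend on $\nu\in\Xi_\kappa$.
\end{proposition}

\begin{proof}
Let $H$ be given by Lemma \ref{l.datum}, and intersect the event of that lemma with the one of Proposition \ref{p.coarse}. By Lemma \ref{l.rate} we have $\mathcal E(\w,u)\leq C\delta(n)$, which is at most $n^{-1/5}$ for $n$ large. Hence Lemma \ref{l.improved} applies to all $2\leq k\leq n$. Since $\delta(n)\leq C\delta(k)$, we conclude by Lemma \ref{l.tilt}.
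\end{proof}

\section{Existence of entire minimizers}\label{s.entire}

In this section we fix $\kappa>0$ and $\zeta\in(13/20,1)$, and we only consider directions in the cap $\{\nu_d\geq d^{-1/2}\}$. On this cap the slope $\sigma_\nu:=-\nu'/\nu_d$ is a bounded, bi-Lipschitz function of $\nu$.

\begin{definition}\label{def:flat}
Let $M\geq1$.
\begin{enumerate}
\item[a)] A function $u=\chi_S\in BV_{\rm loc}(\R^d)$ is \emph{$(M,\nu)$-flat at $z$ up to scale $n$} if both $S\cap B_M(z)$ and $B_M(z)\setminus S$ have measure at least one, and
\[
\int_{B_{k^2}(z)}q_\nu(\nabla u_k)\dx\leq Mk^{2(d-1)-1/2}\qquad\text{for all dyadic }2\leq k\leq n.
\]
\item[b)] A set $\Gamma\subset\Z^d\cap Q_{2n}$ is an \emph{$M$-graph} with slope $\sigma\in\R^{d-1}$ and offset $b\in\R$ if for all $z,\tilde z\in\Gamma$
\[
|z_d-\sigma\cdot z'-b|\leq Mn^\zeta,\qquad|z_d-\tilde z_d-\sigma\cdot(z'-\tilde z')|\leq M|z'-\tilde z'|^\zeta .
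\]
\end{enumerate}
\end{definition}

A minimizing hypersurface need not be a graph. However, \eqref{eq:flat} implies that a fixed proportion of it lies close to one.

\begin{lemma}[H\"older graphs]\label{l.graph}
There is $M\geq1$ such that the following holds for all large $n$. Let $H=\{x\cdot\nu>t\}$ be central and let $u\in\U(n,H)$ satisfy \eqref{eq:flat}. Then there is an $M$-graph $\Gamma\subset Q_{n/2}$ with slope $\sigma_\nu$ and offset $t/\nu_d$ such that $\#\Gamma\geq n^{d-1}/M$, and $u$ is $(M,\nu)$-flat at every point of $\Gamma$ up to scale $n$.
\end{lemma}

\begin{proof}
Write $\sigma:=\sigma_\nu$ and $b:=t/\nu_d$, so that $H=\{x_d>\sigma\cdot x'+b\}$. Set $Q':=Q'_{n/(10d)}$ and fix $\zeta'\in(13/20,\zeta)$.

\medskip

\textbf{Step 1:} \emph{Choice of a base scale.}

\smallskip

If $\eta_d<0$, then $\eta\cdot\nu\leq\sqrt{1-1/d}\,|\eta|$. Hence $(\eta_d)^-\leq Cq_\nu(\eta)$ for all $\eta$. By \eqref{eq:flat} we can therefore fix a dyadic number $k_0\geq2$, independent of $n$, $\nu$ and $u$, such that
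\begin{equation}\label{eq:monotone}
\int_\R(\partial_du_{k_0})^-(x',x_d)\dd x_d\leq\frac14
\end{equation}
for all $x'\in Q'$ outside a set of measure $|Q'|/4$. From now on the constants may depend on $k_0$.

\medskip

\textbf{Step 2:} \emph{The height function.}

\smallskip

For dyadic $k_0\leq k\leq n$ define
\[
\phi_k(x'):=\int_\R\big((\chi_H)_k-u_k\big)(x',x_d)\dd x_d .
\]
This is the average over $x'+(0,k)^{d-1}$ of the function $\int_\R(\chi_H-u)\dd x_d$, and it vanishes outside $Q'_{2n}$. For $i<d$ the derivative $\partial_i+\sigma_i\partial_d$ is taken in a direction orthogonal to $\nu$, so it annihilates $(\chi_H)_k$. Hence $\partial_i\phi_k=-\int_\R(\partial_i+\sigma_i\partial_d)u_k\dd x_d$. As in the proof of Lemma \ref{l.improved}, from \eqref{eq:perp} and \eqref{eq:flat} we deduce
\[
\|\nabla\phi_k\|_{L^1}\leq C\int_{\R^d}|(\nabla u_k)^\perp|\dx\leq C\sqrt{\delta(k)}\,n^{d-1}\leq Ck^{\zeta'-1}n^{d-1}.
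\]
Since $\phi_{2k}$ is an average of translates of $\phi_k$ by vectors of length at most $\sqrt d\,k$, we have $\|\phi_{2k}-\phi_k\|_{L^1}\leq Ck^{\zeta'}n^{d-1}$. Summing over the scales, we find that $\psi:=\phi_{k_0}$ satisfies $\|\psi-\phi_k\|_{L^1}\leq Ck^{\zeta'}n^{d-1}$. Given $|y'|\leq4n$, we choose $k$ comparable to $1+|y'|$ and obtain
\begin{equation}\label{eq:besov}
\|\psi(\cdot+y')-\psi\|_{L^1}\leq2\|\psi-\phi_k\|_{L^1}+|y'|\,\|\nabla\phi_k\|_{L^1}\leq C(1+|y'|)^{\zeta'}n^{d-1}.
\end{equation}
For $y'=(4n,0,\dots,0)$ this gives $\|\psi\|_{L^1}\leq Cn^{\zeta'}n^{d-1}$.

\medskip

\textbf{Step 3:} \emph{Good columns.}

\smallskip

With sums extending over dyadic numbers, define
\begin{align*}
g_1(x')&:=n^{-\zeta}|\psi(x')|+\sum_{1\leq k\leq n}\frac{k^{-\zeta}}{|B'_{2k}|}\int_{B'_{2k}}|\psi(x'+y')-\psi(x')|\dd y',\\
g_2(x')&:=\int_\R\min\{u_{k_0},1-u_{k_0}\}(x',x_d)\dd x_d,\\
g_3(x')&:=\sum_{2\leq k\leq n}k^{1/2-2(d-1)}\int_{B'_{dk^2}(x')\times\R}q_\nu(\nabla u_k)\dd y .
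\end{align*}
Each of these functions has integral at most $Cn^{d-1}$ over $Q'$. For $g_1$ this follows from \eqref{eq:besov} and $\zeta'<\zeta$. For $g_2$ it follows from $\min\{u_{k_0},1-u_{k_0}\}\leq|u_{k_0}-u|$ and $|\D u|(Q'_n\times\R)\leq Cn^{d-1}$. For $g_3$ it follows from \eqref{eq:flat} and $\sum_kk^{1/2}\delta(k)<+\infty$.

Hence there is a set $W\subset Q'$ with $|W|\geq|Q'|/2$ on which \eqref{eq:monotone} holds and $g_1+g_2+g_3\leq C$. For $x',\tilde x'\in W$ let $k$ be the smallest dyadic number with $k\geq|x'-\tilde x'|$. Comparing $\psi(x')$ and $\psi(\tilde x')$ with the mean of $\psi$ over $B'_k(x')$, we get
\begin{equation}\label{eq:holder}
|\psi(x')-\psi(\tilde x')|\leq C(1+|x'-\tilde x'|)^\zeta,\qquad|\psi(x')|\leq Cn^\zeta .
\end{equation}

Let $x'\in W$. The Lipschitz function $\theta:=u_{k_0}(x',\cdot)$ equals $0$ near $-\infty$ and $1$ near $+\infty$. Choose $x_d^*$ with $\theta(x_d^*)=1/2$. By \eqref{eq:monotone}, we have $\theta\leq3/4$ below $x_d^*$ and $\theta\geq1/4$ above $x_d^*$. Therefore $|\theta-\chi_{(x_d^*,+\infty)}|\leq3\min\{\theta,1-\theta\}$, and the bound on $g_2$ yields
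\begin{equation}\label{eq:location}
|x_d^*-\sigma\cdot x'-b-\psi(x')|\leq C .
\end{equation}

For every $z'\in\Z^{d-1}$ such that $z'+[0,1)^{d-1}$ meets $W$, we pick a point $x'$ in the intersection and set $z_d:=\lfloor\sigma\cdot x'+b+\psi(x')\rfloor$. Let $\Gamma$ be the set of the points $z=(z',z_d)$ obtained in this way. Then $\#\Gamma\geq|W|$. By \eqref{eq:holder}, $\Gamma$ is an $M$-graph for $M$ large, and $\Gamma\subset Q_{n/2}$ for $n$ large because $|\sigma\cdot x'+b|\leq n/5$ on $Q'$. By \eqref{eq:location}, the ball $B_M(z)$ contains the cube $(x',x_d^*)+Y_{k_0}$, on which $u$ has mean value $1/2$. Together with the bound on $g_3$, this shows that $u$ is $(M,\nu)$-flat at $z$ up to scale $n$.
\end{proof}

From now on $M$ is fixed. The following elementary estimate is the source of condition \eqref{intro:count}.

\begin{lemma}[Intersections of graphs]\label{l.intersections}
For $j=1,\dots,n$ let $\Gamma_j$ and $\tilde\Gamma_j$ be $M$-graphs with slopes $\sigma_\nu$ and $\sigma_{\tilde\nu}$ and with offsets $b+j$ and $\tilde b+j$, respectively. Then
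\[
\sum_{i,j=1}^n\#(\Gamma_i\cap\tilde\Gamma_j)\leq Cn^d\big(|\nu-\tilde\nu|+n^{-1}\big)^{-\zeta/(1-\zeta)}.
\]
\end{lemma}

\begin{proof}
Let $\theta:=|\sigma_\nu-\sigma_{\tilde\nu}|\leq C$ and $\bar\theta:=\theta+n^{\zeta-1}$. If $\Gamma_i\cap\tilde\Gamma_j\neq\emptyset$, then $|b+i-\tilde b-j|\leq C\bar\theta n$. Hence at most $C\bar\theta n^2$ terms in the sum are nonzero.

Choose a coordinate direction in $\R^{d-1}$ in which the two slopes differ by at least $\theta/\sqrt d$. Suppose that two points of $\Gamma_i\cap\tilde\Gamma_j$ project onto the same line in this direction, at distance $s$ from each other. Then $\theta s/\sqrt d\leq2Ms^\zeta$, and also $s\leq4n$. An $M$-graph has at most one point in each column, and therefore
\[
\#(\Gamma_i\cap\tilde\Gamma_j)\leq Cn^{d-2}\min\{n,\theta^{-1/(1-\zeta)}\}\leq Cn^{d-2}\,\bar\theta^{-1/(1-\zeta)}.
\]
Thus the sum is at most $Cn^d\bar\theta^{-\zeta/(1-\zeta)}$, and $\bar\theta\geq c(|\nu-\tilde\nu|+n^{-1})$.
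\end{proof}

\begin{lemma}[Limits of flat minimizers]\label{l.limit}
Fix $\w$. Along a sequence $n\to+\infty$, let $u^n$ be $\{0,1\}$-valued, minimal in $Q_{\lfloor n/2\rfloor}$, and $(M,\nu_n)$-flat at the origin up to scale $n$. If $\nu_n\to\nu$, then $F(\w)$ has a $\{0,1\}$-valued entire minimizer with asymptotic normal $\nu$ which is non-constant in $B_M$.
\end{lemma}

\begin{proof}
By Lemma \ref{l.density} a), a subsequence of $(u^n)$ converges in $L^1_{\rm loc}(\R^d)$ to some $u\in BV_{\rm loc}(\R^d,\{0,1\})$. Let $w=u$ outside $Q_k$. We choose a ball $B_\rho\supset\ol{Q_k}$ such that $|\D u|$ and $|\D u^n|$ do not charge $\partial B_\rho$ and, along a further subsequence, the traces of $u^n$ converge to that of $u$ in $L^1(\partial B_\rho)$. Comparing $u^n$ with the function equal to $w$ in $B_\rho$ and to $u^n$ elsewhere, we get
\[
F(\w)(u^n,B_\rho)\leq F(\w)(w,B_\rho)+\beta\int_{\partial B_\rho}|u^n-u|\dd\Hd .
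\]
By lower semicontinuity, $F(\w)(u,B_\rho)\leq F(\w)(w,B_\rho)$. Hence $u$ is an entire minimizer. Since $q_{\nu_n}\to q_\nu$ locally uniformly and $q_\nu$ is convex, $u$ is $(M,\nu)$-flat at the origin up to every scale. In particular, $\supp|\D u|$ meets $B_M$.

By Lemma \ref{l.density} a), the functions $u(\rho\,\cdot)$, $\rho\geq1$, are relatively compact in $L^1_{\rm loc}(\R^d)$. Any limit $u^\infty$ as $\rho\to+\infty$ takes each of the values $0$ and $1$ on a set of positive measure in every ball centred at the origin. Given $s\geq1$, choose a dyadic $k=k(\rho)$ with $s\rho\leq k^2\leq4s\rho$. Then
\[
\int_{B_s}q_\nu\big(\nabla[u_k(\rho\,\cdot)]\big)\dx=\rho^{1-d}\int_{B_{s\rho}}q_\nu(\nabla u_k)\dx\leq M(4s)^{d-1}k^{-1/2}\to0 .
\]
As $k/\rho\to0$, the functions $u_k(\rho\,\cdot)$ also converge to $u^\infty$. By lower semicontinuity, $\D u^\infty=\nu|\D u^\infty|$. Thus $u^\infty$ is a non-decreasing function of $x\cdot\nu$, and so $u^\infty=\chi_{\{x\cdot\nu>0\}}$.
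\end{proof}

We are now ready to prove the main result.

\begin{proof}[Proof of Theorem \ref{thm.main}]
Let $0<\gamma<\dim_{\mathcal H}K-13/7$. Since $\zeta/(1-\zeta)=13/7$ for $\zeta=13/20$, we can choose $\zeta>13/20$ such that
\[
s:=\gamma+\frac{\zeta}{1-\zeta}<\dim_{\mathcal H}K .
\]
By the countable stability of the Hausdorff dimension there are $\kappa>0$ and a compact set $K_0\subset K\cap\Xi_\kappa$, contained in one of the caps $\{\pm\nu_i\geq d^{-1/2}\}$, with $\dim_{\mathcal H}K_0>s$. Relabelling and reflecting the coordinates, we may assume that the cap is $\{\nu_d\geq d^{-1/2}\}$. We fix a probability measure $\varrho$ on $K_0$ with $\iint|\nu-\tilde\nu|^{-s}\dd\varrho\dd\varrho<+\infty$. The constants below may depend on $\gamma$, $\zeta$, $\kappa$ and $\varrho$, but not on $n$.

\medskip

\textbf{Step 1:} \emph{Many graphs.}

\smallskip

Let $V_n\subset K_0$ be a maximal $1/n$-separated set, so that $\#V_n\leq Cn^{d-1}$. Let $\varrho_n$ be the image of $\varrho$ under a nearest-point projection onto $V_n$. Then
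\begin{equation}\label{eq:frostman}
\sum_{\nu,\tilde\nu\in V_n}\varrho_n(\nu)\varrho_n(\tilde\nu)\big(|\nu-\tilde\nu|+n^{-1}\big)^{-s}\leq C .
\end{equation}
Let $\Theta_n(\w)$ be the set of all $\nu\in V_n$ for which there is a $\{0,1\}$-valued function that is minimal in $Q_{\lfloor n/2\rfloor}$ for $F(\w)$ and $(M,\nu)$-flat at the origin up to scale $n$.

We apply Proposition \ref{p.flat} to every $\nu\in V_n$ and to each of the media $\tau_{je_d}\w$, $j=1,\dots,n$. For $n$ large, all these events occur simultaneously with probability at least $1-Cn^d\,n^{-3d}\geq1/2$. Let $\w$ belong to their intersection. We apply Lemma \ref{l.graph} to a minimizer in the medium $\tau_{je_d}\w$ and translate the resulting graph by $je_d$. This gives $M$-graphs $\Gamma_{\nu,j}$ with slope $\sigma_\nu$ and offset $b_\nu+j$, where $b_\nu$ does not depend on $j$. They satisfy
\begin{equation}\label{eq:graphs}
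\#\Gamma_{\nu,j}\geq n^{d-1}/M,\qquad\nu\in\Theta_n(\tau_z\w)\quad\text{for every }z\in\Gamma_{\nu,j}.
\end{equation}
For the second property we used that a function which is minimal in $Q_n$ is minimal in $z+Q_{\lfloor n/2\rfloor}$ for every $z\in\Z^d\cap Q_{n/2}$.

\medskip

\textbf{Step 2:} \emph{The second moment estimate.}

\smallskip

For a measure $\pi$ on $V_n$ with total mass $|\pi|$, set
\[
\mathcal I_n(\pi):=\iint\big(|\nu-\tilde\nu|+n^{-1}\big)^{-\gamma}\dd\pi\dd\pi .
\]
Let $\operatorname{cap}_n(\w)$ be the supremum of $|\pi|^2/\mathcal I_n(\pi)$ over all nonzero measures $\pi$ on $\Theta_n(\w)$, with $\operatorname{cap}_n(\w):=0$ if this set is empty. Clearly $\operatorname{cap}_n\leq3^\gamma$.

For $\w$ as in Step 1 and $z\in\Z^d\cap Q_{2n}$ define
\[
\pi_z:=\sum_{\nu\in V_n}\varrho_n(\nu)\,\#\{j:z\in\Gamma_{\nu,j}\}\,\delta_\nu,
\]
where $\delta_\nu$ is the Dirac mass at $\nu$. By \eqref{eq:graphs}, $\pi_z$ is carried by $\Theta_n(\tau_z\w)$, and $\sum_z|\pi_z|\geq n^d/M$. By Lemma \ref{l.intersections} and \eqref{eq:frostman},
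\[
\sum_z\mathcal I_n(\pi_z)=\sum_{\nu,\tilde\nu\in V_n}\frac{\varrho_n(\nu)\varrho_n(\tilde\nu)}{(|\nu-\tilde\nu|+n^{-1})^{\gamma}}\sum_{i,j=1}^n\#(\Gamma_{\nu,i}\cap\Gamma_{\tilde\nu,j})\leq Cn^d .
\]
Hence the Cauchy--Schwarz Inequality gives
\[
\sum_{z\in\Z^d\cap Q_{2n}}\operatorname{cap}_n(\tau_z\w)\geq\frac{\big(\sum_z|\pi_z|\big)^2}{\sum_z\mathcal I_n(\pi_z)}\geq cn^d .
\]
This holds with probability at least $1/2$, so by stationarity $\E[\operatorname{cap}_n]\geq c$. Since $\operatorname{cap}_n$ is bounded, there is $c_1>0$ such that $\P(\operatorname{cap}_n>c_1)\geq c_1$ for all large $n$. Consequently, the event
\[
E:=\{\operatorname{cap}_n>c_1\text{ for infinitely many }n\}
\]
has probability at least $c_1$.

\medskip

\textbf{Step 3:} \emph{Passage to the limit.}

\smallskip

Let $\w\in E$. Along a subsequence there are probability measures $\pi^n$ on $\Theta_n(\w)$ with $\mathcal I_n(\pi^n)\leq1/c_1$, which converge weakly$^*$ to a probability measure $\pi$ on $K_0$. For every $\e>0$ we have $\iint(|\nu-\tilde\nu|+\e)^{-\gamma}\dd\pi\dd\pi\leq1/c_1$. Letting $\e\to0^+$, we infer that $\dim_{\mathcal H}\supp\pi\geq\gamma$.

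Every $\nu\in\supp\pi$ is a limit of directions $\nu_n\in\Theta_n(\w)$. By Lemma \ref{l.limit}, it is the asymptotic normal of an entire minimizer which is non-constant in $B_M$. In particular, $\dim_{\mathcal H}(\Nor(\w)\cap K)\geq\gamma$.

By the Ergodic Theorem, almost surely the set of $z\in\Z^d$ with $\tau_z\w\in E$ has density $\P(E)>0$. This proves ii. Since $\Nor(\tau_z\w)=\Nor(\w)$, it also shows that $\dim_{\mathcal H}(\Nor(\w)\cap K)\geq\gamma$ almost surely. Statement i. follows by letting $\gamma$ increase to $\dim_{\mathcal H}K-13/7$ along a sequence.
\end{proof}

\section{Continuum and lattice media}\label{s.examples}

In this short section we prove the two corollaries. Part b) of the first one uses the shearing argument of Bakhtin and Dow \cite{BD}.

\begin{proof}[Proof of Corollary \ref{c.continuum}]
a) The limit in \eqref{eq:fhom} does not depend on the orientation of the cube, so $\fh$ is invariant under rotations. Thus $\fh(\xi)=\kappa|\xi|$ for some $\kappa>0$, and \eqref{eq:curved} holds for every $\nu$ with $p=\kappa\nu$. It suffices to apply Theorem \ref{thm.main} to the members of a countable base of open sets of $\Sph$.

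b) Assumption \ref{a.1} is clearly satisfied. Let $|\xi|=1$ and let $b\perp\xi$ with $|b|\leq1/2$. The shear $S_bx:=x-(b\cdot x)\xi$ has determinant one, so it preserves the law of $\w$. The transpose of its inverse maps $\eta$ to $\eta+(\xi\cdot\eta)b$.

Let $w$ be a minimizer for $\mu(\w,\ell_\xi,Q_n)$, so that $|\D w|(\ol{Q_n})\leq Cn^d$, and let $\theta:=\mathrm d\D w/\mathrm d|\D w|$. Then $w\circ S_b^{-1}$ is admissible for $\mu(S_b\w,\ell_{\xi+b},S_bQ_n)$, and its energy is
\[
\int_{\ol{Q_n}}\min_{y\in\w}\varphi(S_b(x-y))\,|\theta+(\xi\cdot\theta)b|\dd|\D w| .
\]
The integrand is a minimum of functions of $b$ which are uniformly bounded in $C^2$. Hence the sum of its values at $b$ and $-b$ exceeds twice its value at $0$ by at most $C|b|^2$, where $C$ depends on $\varphi$. Taking expectations and letting $n\to+\infty$, we find
\[
\fh(\xi+b)+\fh(\xi-b)\leq2\fh(\xi)+C|b|^2 .
\]
Since $\fh$ is convex and one-homogeneous, it follows that $\nabla\fh$ is Lipschitz on $\Sph$. This map sends $\Sph$ onto the boundary of the Wulff shape, which has positive $\Hd$-measure. By the area formula, the Hessian of $\fh$ at $\nu$ is positive definite on $\nu^\perp$ for a set of directions $\nu$ of positive measure. We conclude by Remark \ref{r.curvature} and Theorem \ref{thm.main}.
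\end{proof}

\begin{proof}[Proof of Corollary \ref{c.lattice}]
We identify the sites $z$ with the cells $z+Y_1$, and the edges with the relatively open facets between adjacent cells. Let $C_d\geq1$ be such that the inner trace of every $w\in BV(Y_1)$, with mean value $\bar w$, satisfies $\int_{\partial Y_1}|w-\bar w|\dd\Hd\leq C_d|\D w|(Y_1)$. Set $f(\w,x,\xi):=a(\w,x)|\xi|$, where $a:=2C_d\beta$ in the cells, $a:=J_{zz'}$ on the facet between $z$ and $z'$, and $a:=\alpha$ on the remaining $\Hd$-null set. Then $f$ satisfies Assumption \ref{a.1}, with $2C_d\beta$ in place of $\beta$.

Replacing a function by its mean value in one cell strictly lowers the energy, unless the function is already constant in that cell. On functions which are constant in all cells, $F(\w)$ is the lattice energy. Therefore the continuum and the lattice cell problems in $Q_n$ differ by $O(n^{d-1})$, so that $\fh$ is the surface tension of the ferromagnet. Moreover, every $\{0,1\}$-valued entire minimizer $u$ is constant in the cells, and $2u-1$ is a ground configuration. The claim follows from Theorem \ref{thm.main}.
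\end{proof}

\appendix

\section{Measurability}

The set $X:=BV_{\rm loc}(\R^d)$ is a Borel subset of the Polish space $L^1_{\rm loc}(\R^d)$. For $u\in X$ let $\lambda_u$ be the image of $|\D u|$ under the map $x\mapsto(x,\frac{\mathrm d\D u}{\mathrm d|\D u|}(x))$. Let $g\geq0$ be continuous, compactly supported in $x$, and convex and positively one-homogeneous in the second variable. Then $u\mapsto\int g\dd\lambda_u$ is lower semicontinuous. Differences of such functions are dense in $C_c(\R^d\times\Sph)$, so $u\mapsto\lambda_u$ is a Borel map. By the Monotone Class Theorem, $(\w,u)\mapsto F(\w)(u,B)$ is jointly measurable for every Borel set $B$.

Since $\F$ is complete, the Projection Theorem \cite[Theorem III.23]{CV} shows that $m(\cdot,v,R)$ and $\mu(\cdot,v,A)$ are $\F$-measurable. For a box $R$, the function $\mu(\w,v,R)$ depends on $v$ only through its outer trace on $\partial R$, and it is Lipschitz with respect to this trace in $L^1(\partial R)$. The trace is a Borel function of $v$, being a limit of averages. Hence $\mu(\cdot,\cdot,R)$ is jointly measurable, and so is the set of pairs $(\w,u)$ such that $u$ is minimal in $R$ for $F(\w)$. The conditions in Definition \ref{def:flat} a) are closed. Applying the Projection Theorem once more, we see that the events $\{\nu\in\Theta_n\}$ belong to $\F$. As $V_n$ is finite, $\operatorname{cap}_n$ is a random variable.

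\end{document}
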